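\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{Approximation thresholds for TSP with connected\\ neighborhoods in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Euclidean TSP with neighborhoods (TSPN) asks for a shortest tour that meets each of $n$ given regions. We study connected regions in the plane, which may overlap, and prove the following.
(1)~For regions of equal or comparable diameter there is a $(2+\eps)$-approximation algorithm, and ratio $2-\eps$ is NP-hard. The previous ratio for equal diameters, due to Dumitrescu and Mitchell, was $33$.
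(2)~For arbitrary diameters there is an $O(\log n/\log\log n)$-approximation algorithm, improving the ratio $O(\log n)$.
(3)~For arbitrary diameters no constant ratio is possible unless $\mathrm{P}=\mathrm{NP}$, which answers a question of Dumitrescu and Mitchell.
Under the Exponential Time Hypothesis, the ratio in (2) is optimal up to a factor $(\log\log\log n)^{O(1)}$. If the Sliding Scale Conjecture also holds, it is optimal up to a constant.
\end{abstract}

\section{Introduction}

A courier has parcels for $n$ customers. Every customer names a connected part of the plane, such as a park or a few adjoining streets, and will accept the parcel anywhere in it. The courier looks for a shortest closed route that enters all of these {\em neighborhoods}. This is the {\em TSP with neighborhoods} (TSPN). When the neighborhoods are points it is the Euclidean TSP, so it is NP-hard. We ask how well it can be approximated when the neighborhoods have arbitrary shapes and overlap freely.

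\paragraph{Related Work.}
The Euclidean TSP has a polynomial-time approximation scheme (PTAS), found by Arora~\cite{Ar} and Mitchell~\cite{M99}. Arkin and Hassin~\cite{AH} began the study of approximation algorithms for TSPN, obtaining constant ratios for regions whose diameter segments are parallel and of comparable length. Dumitrescu and Mitchell~\cite{DM} removed the assumption on directions. They obtained ratio $33$ for connected regions of the same diameter, and a larger constant for comparable diameters. To our knowledge this is still the best bound for that class. They also gave a PTAS for disjoint unit disks, and asked whether a constant ratio is possible for all connected regions.

Later progress on this question has restricted either the overlaps or the shapes. Mitchell gave a PTAS for disjoint fat regions (\cite{M07}; see also~\cite{Sp}) and a constant ratio for disjoint connected regions~\cite{M10}. Dumitrescu and T\'oth~\cite{DT} gave a constant ratio for arbitrary disks, and Bandyapadhyay et al.~\cite{BC} a PTAS for unit disks and for unit squares. Ghaseminia and Salavatipour~\cite{GS} gave a PTAS for parallel segments of similar length, and deduced ratio $2+\eps$ when both horizontal and vertical segments occur. For general connected regions the best ratio has remained $O(\log n)$, first obtained by Mata and Mitchell~\cite{MM}; see also~\cite{GL,EFS}.

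On the negative side, TSPN is APX-hard~\cite{dB}, even for segments of nearly equal length~\cite{EFS}. Safra and Schwartz~\cite{SS} showed that every constant ratio is NP-hard for {\em disconnected} regions in the plane, and that ratio $2-\eps$ is NP-hard for connected ones. The threshold for connected regions was therefore known only to lie between $2$ and $O(\log n)$.

\paragraph{Summary of Our Results.}
All of our results concern connected regions in the plane.
\begin{description}
\item[(1)] For regions of comparable diameter we give a polynomial-time $(2+\eps)$-approximation algorithm (Theorem~\ref{thm:two}). The ratio of the diameters may even be a small power of $\log n$. The constant $2$ is optimal unless $\mathrm{P}=\mathrm{NP}$, already for equal diameters (Theorem~\ref{thm:twohard}).
\item[(2)] For arbitrary regions we give a polynomial-time $O(\log n/\log\log n)$-approximation algorithm (Theorem~\ref{thm:general}). Its ratio is constant whenever the diameters are within a polylogarithmic factor of one another.
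\item[(3)] For arbitrary regions every constant ratio is NP-hard (Theorem~\ref{thm:hard}). Under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm improves the ratio in (2) by more than a factor $(\log\log\log n)^{O(1)}$. We can remove this last factor only by also assuming the Sliding Scale Conjecture.
\item[(4)] Under ETH, the time needed for ratio $\rho$ is $2^{n^{\Theta(1/\rho)}}$, up to factors polynomial in the input size, throughout the range $13\le\rho\le\log n/(\log\log n)^{1+\eps}$ (Theorems~\ref{thm:general} and~\ref{thm:hard}).
\end{description}
The lower bounds hold for simple rectilinear polygons.

\paragraph{Preliminaries.}
A {\em region} is a connected set that is a finite union of points, segments and closed simple polygons, with rational vertices. The input consists of regions $R_1,\ldots,R_n$, not necessarily distinct, and has total size $N$. A {\em tour} is a closed curve meeting every region. We write $T^*$ for an optimal tour and $L^*$ for its length. In general $|\cdot|$ denotes length, $\#$ denotes cardinality, and $[k]=\{1,\ldots,k\}$. Logarithms are to base $2$. We describe the algorithms with exact arithmetic on lengths; sufficiently fine rational approximations would serve equally well. The perimeter of a segment is twice its length.

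Let $Q$ be a smallest axis-parallel square that meets every region, and let $D\ge0$ be its side length. This square can be found in polynomial time. Its center minimizes the maximum $\ell_\infty$-distance to the regions, and this continuous function agrees at every point with one of $O(N)$ affine functions. It is thus affine on each cell of the arrangement of the lines where two of these functions coincide, and it suffices to try the vertices of that arrangement.

\begin{observation}\label{obs}
{\rm (i)} $L^*\ge 2D$. {\rm (ii)} If a region meets a compact convex set $K$ and has larger diameter than $K$, then it meets the boundary $\partial K$.
\end{observation}

For (i), the bounding box of $T^*$ has a side of length at least $D$. For (ii), the region is connected and is not contained in $K$.

\paragraph{Outline of the Paper.}
Section~\ref{sec:comparable} treats regions of comparable diameter, and Section~\ref{sec:general} uses that algorithm for arbitrary regions. Section~\ref{sec:covers} constructs the hard hypergraphs that we need, and Section~\ref{sec:lower} turns them into TSPN instances. Section~\ref{sec:conclusion} lists open problems.

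\section{Connected Regions of Comparable Diameter}\label{sec:comparable}

In this section all diameters lie in $[1,\Delta]$, and $0<\eps\le1$. The plan is to find a tree of length about $L^*$ that passes very close to every region, and then to walk around a thin neighborhood of the tree. A region that comes close to the tree is too large to hide inside this neighborhood. To find the tree, we first allow a forest and charge a fixed price for each component. This makes the problem local, so that the shifting technique of Hochbaum and Maass~\cite{HM} applies.

We use two elementary lemmas.

\begin{lemma}\label{lem:splice}
Given a finite family of convex polygons and segments with connected union, one can compute in polynomial time a closed curve that contains the boundary of every inclusion-maximal member. Its length is at most the sum of the perimeters.
\end{lemma}

\begin{proof}
Keep one copy of each maximal member. The union is unchanged, so the intersection graph of the remaining sets is connected. Suppose that two of them, $K$ and $K'$, intersect but have disjoint boundaries. Since $\partial K$ is connected, it lies either in the interior of $K'$ or outside $K'$, and maximality excludes the first case. Likewise $\partial K'$ lies outside $K$. But a boundary point of $K\cap K'$ belongs to $\partial K\cap K'$ or to $\partial K'\cap K$, a contradiction. So intersecting members have intersecting boundaries, and we can splice all the boundaries together at common points.
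\end{proof}

\begin{lemma}\label{lem:split}
A tree of length $\lambda$ can be cut into at most $4\lambda+1$ connected pieces, each of length at most $1/2$, with total length $\lambda$.
\end{lemma}

\begin{proof}
Root the tree. While its length exceeds $1/2$, take a lowest point $v$, possibly inside an edge, below which there is length at least $1/4$. Each branch below $v$ has length at most $1/4$, so some of these branches have total length in $[1/4,1/2]$. Detach them, with a copy of $v$, as one piece. What remains is connected.
\end{proof}

Set
\[
\eta=\frac{\eps}{8},\qquad g=\frac{\eps\eta}{4},\qquad
\Lambda=\frac{16\Delta}{\eps},\qquad r=\frac{2\Lambda}{\eps}+2\Delta,\qquad
J=\Big\lceil\frac{6(\Lambda+3)}{\eps}\Big\rceil ,
\]
and let $S=[-\eta,\eta]^2$. A {\em network} is a finite graph whose vertices are placed at points of the grid $g\mathbb{Z}^2$ and whose edges are straight segments. If a network $F$ has $\kappa$ components as a graph, its {\em weight} is
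\[
\wt(F)=|F|+\Lambda\kappa .
\]
A vertex $v$ {\em serves} a region if the square $v+S$ meets the region, and a network serves the regions that its vertices serve. A vertex serving $R_i$ is within distance $\sqrt2\,\eta+\Delta\le2\Delta$ of every point of $R_i$. Fix a reference point $x_i\in R_i$ for each $i$.

\medskip
\noindent{\bf Algorithm A.} Input: regions with diameters in $[1,\Delta]$.

\smallskip
\noindent{\em Step 1.} If $D\le1/2$, output $\partial Q$ and stop.

\smallskip
\noindent{\em Step 2.} For each $j=0,\ldots,J-1$, tile the plane with half-open square {\em cells} of side $2rJ$, one of which has a corner at $(2rj,2rj)$. Assign each region to the cell containing its reference point. For each cell that receives a region, find by exhaustive search a minimum-weight network that serves the regions assigned to it and has its vertices at distinct grid points within distance $r$ of the cell. Take the disjoint union of these networks. Let $F$ be the lightest of the $J$ unions, and let $\kappa$ be its number of components. By minimality, each component is a tree.

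\smallskip
\noindent{\em Step 3.} Define the distance between two components of $F$ as the least distance between their vertices. Compute a minimum spanning tree on the components, and realize its edges by segments, called {\em links}.

\smallskip
\noindent{\em Step 4.} Cut each component of $F$ into pieces by Lemma~\ref{lem:split}, and replace each piece $P$ by the convex polygon $\conv(P)+S$. Apply Lemma~\ref{lem:splice} to these polygons and the links, and output the resulting curve.

\medskip
For the analysis, choose points $u_i\in R_i\cap T^*$, and number the regions so that $u_1,\ldots,u_n$ appear in this order along $T^*$. Put
\[
e_i=\max\{0,\,|u_iu_{i+1}|-\Lambda\},\qquad E=e_1+\cdots+e_{n-1}.
\]
The quantity $E$ is saved in Step 2 and spent in Step 3. In the next two lemmas the algorithm has passed Step 1, so $L^*>1$ by Observation~\ref{obs}.

\begin{lemma}\label{lem:weight}
$\wt(F)\le(1+3\eps)L^*+\Lambda-E$.
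\end{lemma}

\begin{proof}
Delete from the path $u_1u_2\cdots u_n$ all edges longer than $\Lambda$, say $h$ of them. There remain $h+1$ paths, of total length $\lambda\le L^*-h\Lambda-E$. With at most $\eps L^*/\Lambda$ further cuts, we divide them into subpaths of length at most $\Lambda/\eps$.

On a subpath of length $\mu$, mark the points at arc length $0,\eta/2,\eta,\ldots$ from its start. Move each mark to a nearest grid point, and join consecutive marks. The resulting grid path has at most $2\mu/\eta$ edges, each of length at most $\eta/2+2g=(1+\eps)\eta/2$. Its length is therefore at most $(1+\eps)\mu\le2\Lambda/\eps$. Every point of the subpath is within $\eta/2+g\le\eta$ of one of its vertices. Hence the grid paths together serve all regions, and the sum $W$ of their weights satisfies
\[
W\le(1+\eps)\lambda+\Lambda(h+1)+\eps L^*\le(1+2\eps)L^*+\Lambda-E .
\]

If a grid path serves $R_i$, then all its vertices are within distance $r$ of $x_i$. So for any $j$ and any cell, the grid paths that serve regions assigned to that cell form a candidate in Step 2, after identifying coincident vertices, which does not increase the weight.

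A given path is used in this way only by cells that meet the square of side $2r$ centered at its first vertex. This square is split by a vertical cell boundary for one value of $j$, and by a horizontal one for one value of $j$. It therefore lies in a single cell for all but two values of $j$, and it always meets at most four cells. Averaging over $j$ gives $\wt(F)\le(1+6/J)W$. Finally, $W\le3L^*+\Lambda\le(\Lambda+3)L^*$, so $6W/J\le\eps L^*$.
\end{proof}

\begin{lemma}\label{lem:links}
The network $F$ and the links have total length at most $(1+4\eps)L^*$, and $\kappa\le2L^*$.
\end{lemma}

\begin{proof}
For each $i$, let $f(i)$ be a component that serves $R_i$ and belongs to the network computed for the cell of $x_i$. Every component equals $f(i)$ for some $i$, since otherwise it could be deleted from a minimum-weight network. Thus the pairs $\{f(i),f(i+1)\}$ form a connected graph on the components. The distance between $f(i)$ and $f(i+1)$ is at most $|u_iu_{i+1}|+4\Delta\le\Lambda+4\Delta+e_i$. A spanning tree of this graph uses $\kappa-1$ different indices $i$, so the links have total length at most $(\kappa-1)(\Lambda+4\Delta)+E$.

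Add $|F|=\wt(F)-\Lambda\kappa$ and apply Lemma~\ref{lem:weight}. The total is at most $(1+3\eps)L^*+4\Delta(\kappa-1)$. Lemma~\ref{lem:weight} also gives $\Lambda(\kappa-1)\le4L^*$. Hence $4\Delta(\kappa-1)\le\eps L^*$ and $\kappa\le1+L^*/4\le2L^*$.
\end{proof}

\begin{theorem}\label{thm:two}
There is an absolute constant $c$ with the following property. Given connected regions whose diameters lie in $[1,\Delta]$, and $0<\eps\le1$, one can compute a tour of length at most $(2+\eps)L^*$ in time $2^{O((\Delta/\eps)^c)}N^{O(1)}$.
\end{theorem}

\begin{proof}
If Algorithm A stops in Step 1, then $Q$ has diameter less than $1$. By Observation~\ref{obs}, $\partial Q$ is a tour, and its length is $4D\le2L^*$.

Otherwise, the polygons and links in Step 4 have connected union, so Lemma~\ref{lem:splice} applies. Each polygon has diameter at most $1/2+2\sqrt2\,\eta<1$. Every region is served by $F$, so it meets one of the polygons, and therefore meets a maximal member of the family containing that polygon. This member has nonempty interior, so it is not a link. By Observation~\ref{obs}, the region meets its boundary. The output is thus a tour.

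Walking around a piece $P$ shows that $\conv(P)$ has perimeter at most $2|P|$. So $\conv(P)+S$ has perimeter at most $2|P|+8\eta=2|P|+\eps$. By Lemmas~\ref{lem:split} and~\ref{lem:links}, there are at most $4|F|+\kappa\le22L^*$ pieces. The output therefore has length at most
\[
2(1+4\eps)L^*+22\eps L^*=(2+30\eps)L^* ,
\]
and we run the algorithm with $\eps/30$ in place of $\eps$.

Step 2 examines at most $nJ$ cells, and only $(\Delta/\eps)^{O(1)}$ grid points are available to each. This bounds the cost of the exhaustive search. It also shows that the number of pieces is at most $n(\Delta/\eps)^{O(1)}$.
\end{proof}

\paragraph{Comparison with \cite{DM}.}
The algorithms of \cite{AH,DM} fix a representative point in each region, using a greedy family of stabbing lines, and then visit these points. In \cite{DM}, two classes of directions are handled separately and their tours are combined. Algorithm A never decides where a region is to be visited, and needs no classification by direction. We do follow \cite{AH,DM} in using a smallest touching box when the optimal tour is short.

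\section{Arbitrary Connected Regions}\label{sec:general}

Paying a constant for each of $O(\log n)$ scales is the familiar route to a logarithmic ratio. Theorem~\ref{thm:two} lets us pay once for $\Omega(\log\log n)$ consecutive scales.

\medskip
\noindent{\bf Algorithm B.} Input: arbitrary regions, and a parameter $\Delta\ge2$.

\smallskip
\noindent{\em Step 1.} Compute $Q$. If $D=0$, output the point $Q$ and stop. Otherwise, use $\partial Q$ to visit the regions of diameter greater than $2D$.

\smallskip
\noindent{\em Step 2.} Choose a point in each region of diameter at most $D/n$, and visit these points by doubling their minimum spanning tree.

\smallskip
\noindent{\em Step 3.} Divide the remaining regions into classes, where class $j\ge1$ holds the diameters in $(\Delta^{j-1}D/n,\ \Delta^jD/n]$. Rescale each nonempty class and apply Theorem~\ref{thm:two} to it with $\eps=1$.

\smallskip
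\noindent{\em Step 4.} Attach each curve from Steps 2 and 3 to $\partial Q$ by a shortest segment, traversed twice.

\begin{theorem}\label{thm:general}
Let $n$ connected regions in the plane be given.
\begin{description}
\item[(a)] An $O(\log n/\log\log n)$-approximate tour can be computed in polynomial time. If the diameters are within a factor $\Gamma$ of one another, the ratio is also $O(1+\log\Gamma/\log\log n)$.
\item[(b)] For every $\rho\ge13$, a $\rho$-approximate tour can be computed in time $2^{O(n^{c'/\rho})}N^{O(1)}$, where $c'$ is an absolute constant.
\end{description}
\end{theorem}

\begin{proof}
By Observation~\ref{obs}, $\partial Q$ meets the regions of Step 1 and has length at most $2L^*$. Detours of total length at most $2D\le L^*$ make $T^*$ pass through the points of Step 2, so that step costs at most $4L^*$. Each class in Step 3 costs at most $3L^*$.

Every curve from Steps 2 and 3 meets a region of diameter at most $2D$, and this region meets $Q$. The curve is therefore within distance $2D$ of $\partial Q$, and attaching it costs at most $4D\le2L^*$. With $t$ nonempty classes, the output has length at most $(8+5t)L^*$. We have
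\[
t\le\Big\lceil\frac{\log 2n}{\log\Delta}\Big\rceil\qquad\text{and}\qquad t\le2+\frac{\log\Gamma}{\log\Delta},
\]
and the running time is $2^{O(\Delta^c)}N^{O(1)}$. For (a), take $\Delta=\max\{2,(\log n)^{1/c}\}$. For (b), put $t_0=\lfloor(\rho-8)/5\rfloor\ge\rho/18$ and take $\Delta=\max\{2,(2n)^{1/t_0}\}$, so that $t\le t_0$.
\end{proof}

\section{Covers in Hypergraphs}\label{sec:covers}

A {\em cover} of a hypergraph is a set of vertices that meets every edge. Our lower bounds need hypergraphs on $m$ vertices for which it is hard to tell whether $m/k$ vertices suffice for a cover or almost all are needed. For constant $k$, such a gap is known from the work of Dinur, Guruswami, Khot and Regev~\cite{DGKR}. We need $k$ to grow, while $m$ stays bounded by a fixed polynomial and the logarithm of the number of edges stays nearly linear in $k$. We derive this from probabilistically checkable proofs. The final list-decoding step follows the pattern of the set cover reductions in \cite{LY,BGLR}.

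Let $q=q(s)\le s$ and $\sigma=\sigma(s)$. A {\em $(q,\sigma)$-reduction} is a polynomial-time map from 3SAT formulas of size $s$ to systems of constraints, each on $q$ variables, over an alphabet $\Sigma$ with $2\le\#\Sigma\le s^{O(1)}$. The constraints are given as circuits. If the formula is satisfiable, some assignment satisfies all the constraints. If it is not, every assignment satisfies at most a $\sigma$ fraction of them. We use two published results.

\begin{fact}[Dinur, Fischer, Kindler, Raz and Safra \cite{DFKRS}]\label{fact:dfkrs}
For every constant $0<\beta<1$, there is a $(q,\sigma)$-reduction with $q=O(1)$ and $\sigma=2^{-(\log s)^\beta}$.
\end{fact}

\begin{fact}[Dinur, Harsha and Kindler \cite{DHK}]\label{fact:dhk}
There is a $(q,\sigma)$-reduction with $q=(\log\log s)^{O(1)}$ and $\sigma=s^{-\Omega(1)}$.
\end{fact}

The Sliding Scale Conjecture of Bellare, Goldwasser, Lund and Russell~\cite{BGLR} implies that one can have $q=O(1)$ and $\sigma=s^{-\Omega(1)}$ simultaneously.

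We first construct a list-recoverable code, by the method of conditional expectations. A {\em transversal} of $[w]\times[k]$ is a subset containing exactly one element of each row $\{i\}\times[k]$.

\begin{lemma}\label{lem:code}
Suppose that $0<\theta<1$ and $(1-\theta)^w\le1/\nu$. In time $\nu^{O(1)}2^{O(wk)}$ one can construct transversals $C_1,\ldots,C_\nu$ of $[w]\times[k]$ with the following property. Every set $Y\subseteq[w]\times[k]$ with $\#Y\le(1-\theta)wk$ contains $C_i$ for at most $wk+1$ indices $i$.
\end{lemma}

\begin{proof}
We choose the transversals one at a time. Let $z(Y)$ count those chosen so far that lie in $Y$, and let $\Psi=\sum_Y2^{z(Y)}$, summed over all $Y$ with $\#Y\le(1-\theta)wk$. Initially $\Psi\le2^{wk}$. By the inequality of arithmetic and geometric means, a uniformly random transversal lies in such a set $Y$ with probability at most $(1-\theta)^w\le1/\nu$. Some choice therefore multiplies $\Psi$ by at most $1+1/\nu$, and we find it by trying all $k^w$ transversals. At the end $\Psi\le(1+1/\nu)^\nu2^{wk}<2^{wk+2}$.
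\end{proof}

\begin{proposition}\label{prop:hyper}
Fix a $(q,\sigma)$-reduction and a constant $0<\delta<1$. There is a constant $C$ for which the following holds. Given a formula of size $s\ge2$ and an integer $k$ with
\begin{equation}\label{eq:cond}
2\le k\le s\qquad\text{and}\qquad(Ckq\log s)^q\le1/\sigma,
\end{equation}
one can construct in time $s^{O(q^2k)}$ a hypergraph with $m=s^{O(1)}$ vertices and $s^{O(q^2k)}$ edges, all nonempty, such that:
\begin{description}
\item[(i)] if the formula is satisfiable, there is a cover of size $m/k$;
\item[(ii)] otherwise, every cover has size greater than $(1-\delta)m$.
\end{description}
The implied constants do not depend on $k$.
\end{proposition}

\begin{proof}
Apply the reduction, and put
\[
b=\lceil8q/\delta\rceil,\qquad w=\lceil(2b/\delta)\ln\#\Sigma\rceil=O(q\log s).
\]
By repeating all constraints equally often, we may assume that their number $M$ is at least $b$. Choose a prime $p$ with $qM\le p\le2qM$. Identify the $qM$ occurrences of variables in constraints with distinct elements of $\mathbb{Z}_p$, and label each such element by its variable. Label the other elements by arbitrary variables.

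\smallskip
\noindent{\em Vertices.} For each $(u,v)\in\mathbb{Z}_p^2$ we have a {\em block}, the sequence $u,u+v,\ldots,u+(b-1)v$. The entries of a random block are uniform and pairwise independent, as in two-point sampling~\cite{CG}. We say that a block {\em contains} the variables that label its entries. Give each block $B$ its own copy $V_B$ of $[w]\times[k]$. These copies form the vertex set, so $m=p^2wk=s^{O(1)}$.

Use Lemma~\ref{lem:code}, with $\theta=\delta/2$ and $\nu=(\#\Sigma)^b$, to associate a transversal with every word of $\Sigma^b$. An assignment $\alpha$ spells a word along each block $B$, and so determines a transversal $V_B(\alpha)\subseteq V_B$. Let $V(\alpha)=\bigcup_BV_B(\alpha)$. This set has size $m/k$.

\smallskip
\noindent{\em Edges.} Consider a constraint on variables $y_1,\ldots,y_q$, and blocks $B_1,\ldots,B_q$ such that $B_i$ contains $y_i$ for each $i$. Declare a nonempty set $e\subseteq V_{B_1}\cup\cdots\cup V_{B_q}$ to be an edge if it meets $V(\alpha)$ for every assignment $\alpha$ satisfying this constraint. We do this for all constraints and all such choices of blocks.

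There are at most $Mp^{2q}2^{qwk}=s^{O(q^2k)}$ candidates. Testing one involves at most $qb$ variables, and so takes time $s^{O(q^2)}$. If $\alpha$ satisfies all constraints, then $V(\alpha)$ is a cover. This proves (i).

\smallskip
\noindent{\em Proof of} (ii). Let $X$ be a cover with $\#X\le(1-\delta)m$. Call a block $B$ {\em good} if $\#(X\cap V_B)\le(1-\delta/2)wk$. The fraction of blocks that are not good is at most $(1-\delta)/(1-\delta/2)\le1-\delta/2$.

Let $U$ be the set of elements of $\mathbb{Z}_p$ that occur in no good block, and put $\xi=\#U/p$. If $\xi>0$, Chebyshev's inequality shows that a random block avoids $U$ with probability at most $1/(\xi b)$. All good blocks avoid $U$, so $\xi\le2/(\delta b)\le1/(4q)$. Thus $\#U\le M/2$. It follows that, for at least half of the constraints, every variable is contained in a good block.

For each variable $y$ contained in a good block, fix one such block $B(y)$ and define the list
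\[
A(y)=\{\alpha(y)\ :\ V_{B(y)}(\alpha)\subseteq X\}.
\]
The word along $B(y)$ determines $\alpha(y)$, so Lemma~\ref{lem:code} gives $\#A(y)\le wk+1$.

Take a constraint whose variables $y_1,\ldots,y_q$ all have lists, and let
\[
e=\big(V_{B(y_1)}\cup\cdots\cup V_{B(y_q)}\big)\setminus X .
\]
This set is nonempty because the blocks are good, and it is not an edge because $X$ misses it. Hence some assignment $\alpha$ satisfies the constraint and has $V(\alpha)\cap e=\emptyset$. This means that $\alpha(y_i)\in A(y_i)$ for every $i$.

Now give each variable with a nonempty list an independent random value from its list, and give the other variables arbitrary values. The expected fraction of satisfied constraints is at least $\frac12(wk+1)^{-q}$. For a sufficiently large constant $C$, this exceeds $\sigma$ by \eqref{eq:cond}. So the formula is satisfiable.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

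The idea of representing the edges of a hypergraph by connected regions is due to Safra and Schwartz~\cite{SS}. We use a long periodic gadget that is confined to a horizontal strip. Many such gadgets, at different scales, fit in disjoint strips above one base line. If there is a small cover, they all share the cost of that line. If there is not, the tour must pay in each strip separately.

Fix a hypergraph on the vertex set $[m]$, with nonempty edges. Take a spacing $a>0$, an integer $t\ge3$, and a positive multiple $W$ of $ma$. Put $h=tma$. The {\em teeth} are the vertical segments
\[
\tau_i=\{ia\}\times[a,h],\qquad i=1,\ldots,W/a .
\]
For $0\le j<W/(ma)$, {\em group} $j$ consists of the teeth $\tau_{jm+v}$ with $v\in[m]$. For each group $j$ and each edge $e$, put $x=(jm+\max e)a$ and form the {\em comb}
\[
\big([x-ma,\,x]\times\{h\}\big)\ \cup\ \bigcup_{v\in e}\tau_{jm+v}.
\]
A comb is a tree. Its bounding box is $[x-ma,x]\times[a,h]$, and it contains the opposite corners $(x-ma,h)$ and $(x,a)$ of that box. All these combs therefore have the same diameter.

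We call this collection of combs a {\em row}. Its {\em base} is the segment $[0,W]\times\{0\}$, and its {\em strip} is the open set $Z=\mathbb{R}\times(a/2,2h)$, which contains all the combs.

\begin{lemma}\label{lem:row}
\begin{description}
\item[(i)] If there is a cover of size at most $m/k$, then a closed curve containing the base can be made to meet all combs of the row at extra cost at most $2W/k$.
\item[(ii)] Suppose that every cover has size at least $(1-\delta)m$. Let $T$ be a closed curve that meets all combs of the row and is not contained in $Z$. Then the length of $T$ inside $Z$ is at least $(1-\delta)W/(1+3/t)$.
\end{description}
\end{lemma}

\begin{proof}
(i) In each group, make a vertical detour of length $2a$ from the base to the lower end of each tooth in the cover. There are at most $W/(ak)$ detours.

(ii) The part of $T$ in $Z$ consists of arcs with both ends on $\partial Z$. Call an arc {\em high} if it meets the line $y=h$, and {\em low} otherwise.

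The teeth are at distance at least $a$ from one another and at least $a/2$ from $\partial Z$. So a low arc that meets $i$ teeth has length at least $ia$.

A high arc has length $\lambda\ge2(h-a/2)\ge h$. The combs of group $j$ have their $x$-coordinates in $[(j-1)ma,(j+1)ma]$. Hence the arc meets combs of at most
\[
\frac{\lambda}{ma}+3\le\Big(1+\frac3t\Big)\frac{\lambda}{ma}
\]
groups.

Let $G$ be the number of groups with a comb that is met by a high arc. The high arcs have total length at least $Gma/(1+3/t)$. In each of the other $W/(ma)-G$ groups, the teeth met by low arcs form a cover. So the low arcs have total length at least $(1-\delta)(W-Gma)$. Adding the two bounds proves (ii).
\end{proof}

\subsection*{Regions of the Same Diameter}

\begin{theorem}\label{thm:twohard}
For every $\eps>0$, it is NP-hard to approximate TSPN within a factor $2-\eps$, even for connected regions that all have the same diameter.
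\end{theorem}

\begin{proof}
Let $t$ be a large constant. Apply Proposition~\ref{prop:hyper} with $k=t$ and $\delta=1/t$, using Fact~\ref{fact:dfkrs} with $\beta=1/2$. Condition \eqref{eq:cond} holds for large $s$, and the construction takes polynomial time.

Build a row with $a=1$, $h=tm$ and $W=th$. Add its image under the half-turn about $(W/2,0)$, and then the translates of both rows by $(0,4h)$. The four strips are disjoint, and the bases are the two horizontal sides of the rectangle $[0,W]\times[0,4h]$.

If the formula is satisfiable, the boundary of this rectangle and Lemma~\ref{lem:row}(i) give
\[
L^*\le2W+8h+8W/t=(2+16/t)W .
\]
Otherwise, a tour lies in no single strip, and Lemma~\ref{lem:row}(ii) gives $L^*\ge4(1-1/t)W/(1+3/t)$. The ratio of the two bounds tends to $2$ as $t$ grows.
\end{proof}

These combs even have parallel diameter segments, so the theorem also applies to the class studied in~\cite{AH}.

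\subsection*{Regions of Arbitrary Diameter}

\begin{proposition}\label{prop:gap}
Fix a $(q,\sigma)$-reduction, and let $C$ be the constant of Proposition~\ref{prop:hyper} for $\delta=1/2$. Given a formula of size $s$ and an integer $k$ satisfying \eqref{eq:cond}, one can construct in time $s^{O(q^2k)}$ a set of connected regions and a number $W$ with the following property. If the formula is satisfiable, then $L^*\le4W$, and otherwise $L^*\ge kW/4$.
\end{proposition}

\begin{proof}
Take the hypergraph of Proposition~\ref{prop:hyper}, and put
\[
a_j=(12m)^j,\qquad W=ma_{k-1}.
\]
For $j=0,\ldots,k-1$, build a row with spacing $a_j$, with $t=3$, and with base $[0,W]\times\{0\}$. The strip of row $j$ is
\[
\mathbb{R}\times(a_j/2,\,6ma_j)=\mathbb{R}\times(a_j/2,\,a_{j+1}/2),
\]
so the strips are disjoint. There are at most $2(12m)^{k-1}=s^{O(k)}$ groups in all, and the coordinates are integers with $O(k\log s)$ bits. This gives the time bound.

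If the formula is satisfiable, traverse the base in both directions and apply Lemma~\ref{lem:row}(i) to each row. The cost is at most $2W+k\cdot2W/k=4W$. Otherwise, since $k\ge2$, a tour lies in no single strip. By Lemma~\ref{lem:row}(ii), it has length at least $W/4$ in each of the $k$ strips.
\end{proof}

In particular, any approximation algorithm with ratio at most $k/32$ on these instances decides the formula.

ETH~\cite{IP} asserts that 3SAT on $v$ variables requires time $2^{\Omega(v)}$. A formula without repeated clauses has size $s=O(v^3\log v)$, so ETH rules out time $2^{O(s^{1/4})}$. This is the only consequence of ETH that we use.

\begin{theorem}\label{thm:hard}
The following hold for TSPN with $n$ connected regions in the plane.
\begin{description}
\item[(a)] For every constant $\rho$, approximation within a factor $\rho$ is NP-hard.
\item[(b)] Assume ETH. There is a constant $c''$ such that no polynomial-time algorithm achieves ratio
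\[
\frac{\log n}{\log\log n\,(\log\log\log n)^{c''}} .
\]
\item[(c)] Assume ETH and the Sliding Scale Conjecture. There is a constant $\gamma>0$ such that no polynomial-time algorithm achieves ratio $\gamma\log n/\log\log n$.
\item[(d)] Assume ETH. For every $\eps>0$ there is a constant $\gamma>0$ with the following property. Let $\rho(n)\ge1$ be nondecreasing and computable in polynomial time, with $\rho(n)\le\log n/(\log\log n)^{1+\eps}$ for large $n$. Then no algorithm achieves ratio $\rho(n)$ in time $2^{O(n^{\gamma/\rho(n)})}N^{O(1)}$.
\end{description}
\end{theorem}

\begin{proof}
Throughout, $s$ is sufficiently large. By repeating regions, we may raise the number of regions in an instance to any larger value.

(a) Use Proposition~\ref{prop:gap} and Fact~\ref{fact:dfkrs}, with $\beta=1/2$ and $k=\lceil32\rho\rceil$.

(b) and (c) Use a reduction with $\sigma\le s^{-\zeta}$, where $0<\zeta\le1/5$ is a constant. For (b) it comes from Fact~\ref{fact:dhk}, and $q\le(\log\log s)^d$ for some constant $d$. For (c) it comes from the conjecture, and $q$ is constant. Put $k=\lfloor s^{\zeta/(2q)}\rfloor$. Then
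\[
(Ckq\log s)^q\le s^{\zeta/2}(Cq\log s)^q\le s^\zeta,
\]
so \eqref{eq:cond} holds. Pad the instance of Proposition~\ref{prop:gap} to $n=s^{Aq^2k}$ regions, for a large integer constant $A$. Since $k\le s^{1/10}$, constructing the instance and running a polynomial-time algorithm on it takes time $2^{O(s^{1/4})}$. Under ETH, that algorithm cannot have ratio at most $k/32$.

It remains to express $k$ in terms of $n$. We have $\log\log n\ge\log k=\Omega((\log s)/q)$, and therefore
\[
k=\frac{\log n}{Aq^2\log s}=\Omega\Big(\frac{\log n}{q^3\log\log n}\Big).
\]
This proves (c). The same inequality gives $\log\log n\ge\sqrt{\log s}$, so $q=O((\log\log\log n)^d)$. This proves (b), with $c''=3d+1$.

(d) Use Fact~\ref{fact:dfkrs} with $1/(1+\eps)<\beta<1$. Now $q$ is constant, so Proposition~\ref{prop:gap} takes time at most $s^{Ak}$ for a constant $A\ge1$ that depends only on $\eps$. Let $n$ be the least power of two with
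\[
\log n\ge33A\,\rho(n)\log s .
\]
It exists because $\rho(n)=o(\log n)$. Put $k=\lceil32\rho(n)\rceil$, so that $s^{Ak}\le n$. The minimality of $n$ and the monotonicity of $\rho$ give $\log n-1<33A\,\rho(n)\log s$. Hence
\[
n^{1/\rho(n)}\le2s^{33A}\qquad\text{and}\qquad(\log\log n)^{1+\eps}=O(\log s).
\]
By the second bound, both $k$ and $\log n$ are at most $2^{O((\log s)^{1/(1+\eps)})}$. So \eqref{eq:cond} holds, and $n=2^{s^{o(1)}}$. Pad the instance to exactly $n$ regions; its size is then $n^{O(1)}$. With $\gamma=1/(132A)$, the first bound gives $n^{\gamma/\rho(n)}=O(s^{1/4})$. An algorithm as in the statement would thus decide the formula in time $2^{O(s^{1/4})}$, contrary to ETH.
\end{proof}

\noindent{\bf Remark.} Theorems~\ref{thm:twohard} and~\ref{thm:hard} also hold for simple rectilinear polygons. Replace every comb by its Minkowski sum with a square of side $1/(10n)$ centered at the origin. Equal diameters remain equal, and the optimum decreases by less than $1$, which does not affect the arguments.

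\section{Conclusion}\label{sec:conclusion}

We leave the following questions open.
\begin{description}
\item[(1)] Does ETH alone rule out ratio $o(\log n/\log\log n)$? It would suffice to prove the conclusion of Proposition~\ref{prop:hyper}, for some constant $\delta$, with $k=s^{\Omega(1)}$ and with $s^{O(k)}$ edges and running time.
\item[(2)] Is there a constant ratio for overlapping convex regions of arbitrary sizes, or even for segments? Can ratio $2$ be beaten for unit segments of arbitrary orientation? Our hard regions are far from convex.
\item[(3)] Is there a PTAS for pairwise-disjoint connected regions? This was asked in~\cite{DM}. Our lower bounds do not address it, because the combs in a group share their teeth.
\end{description}

\end{document}
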